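\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\per}{\mathsf p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\val}{\mathrm{val}}
\DeclareMathOperator*{\Res}{Res}

\title[Modular symbols and congruences]{Modular symbols and congruences for the critical values of $L$-functions on $\GL(n)$}
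\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vatsal proved that congruent modular forms have congruent critical $L$-values. We extend this to $\GL(n)$ for every $n$, for conjugate self-dual representations over a CM field and for symplectic representations over $\Q$. The result covers Rankin--Selberg products with $\GL(n-1)$, standard $L$-functions in the symplectic case, and ratios of critical values. The levels are arbitrary, and the primes to be excluded depend on only one of the two congruent representations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If two Hecke eigenforms are congruent, one expects the algebraic parts of their critical $L$-values to be congruent too. For the degree two $L$-functions of modular forms this is a theorem of Vatsal \cite{Va}, and it is the analytic half of the comparison of Iwasawa invariants in \cite{GV}. Ray, Sujatha and Vatsal \cite{RSV} study symmetric squares. Narayanan and Raghuram \cite{NR} use the Eisenstein cohomology of $\GL(4)$ to treat ratios of critical values on $\GL(2)\times\GL(2)$. In all these works the congruent objects are modular forms. A congruence of eigenvalues is first turned into a congruence of eigenvectors, by means of $q$-expansions or of multiplicity one modulo $\ell$, and different levels are compared by Ihara's lemma. In this article we prove the expected congruences on $\GL(n)$ without any of these tools.

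\smallskip

Call a cohomological cuspidal representation of $\GL_n(\A_F)$ \emph{polarized} if $F$ is a CM field and it is conjugate self-dual, or if $F=\Q$ and it is self-dual of symplectic type. Fix a polarized $\pi_0$ whose weight is mildly regular (Sect.\,\ref{sec:critical}). Let $\pi$ be any polarized representation of the same weight, unramified at $\ell$ but otherwise of arbitrary level. Let $\tau$ be any cohomological cuspidal representation of $\GL_{n-1}(\A_F)$ unramified at $\ell$, and let $j$ be an integer at which the weights interlace. Suppose that the mod $\ell$ Galois representation of $\pi_0$ is absolutely irreducible over $F(\zeta_\ell)$. We prove that, for $\ell$ outside a finite set which is independent of $\pi$, $\tau$ and $j$,
\begin{equation}\label{eq:intro}
\pi\equiv\pi_0 \pmod{\ell^r}\ \Longrightarrow\
\gamma\,\frac{L^{S'}(\frac12+j,\pi\times\tau)}{\per(\pi)\,\per(\tau)}\ \equiv\
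\gamma\,\frac{L^{S'}(\frac12+j,\pi_0\times\tau)}{\per(\pi_0)\,\per(\tau)} \pmod{\ell^r}.
\end{equation}
Here $r$ is a positive rational number, $S'$ contains the ramified primes, and $\gamma\ne0$ is an archimedean constant. The periods $\per(\pi)$ and $\per(\pi_0)$ are canonical in Vatsal's sense: they are defined by primitive integral cohomology classes. This is Thm.\,\ref{thm:main}, which in the symplectic case also gives the congruence for the standard $L$-values twisted by Dirichlet characters of conductor prime to $\ell$. It rests on Thm.\,\ref{thm:classes}, which says that the primitive classes themselves are congruent. In Cor.\,\ref{cor:ratios} we deduce congruences for ratios of critical values, of the kind considered in \cite{NR}. Cor.\,\ref{cor:sym} applies all this to every odd symmetric power of a modular form.

\smallskip

The uniformity in $\pi$ matters. At a fixed level there are only finitely many congruence primes, so a finite exceptional set which depends on that level could contain them all. Our set consists of small or ramified primes, the primes at which an adjoint Selmer group of $\pi_0$ is nonzero, and the primes dividing one or two explicit $L$-values of $\pi_0$. At primes of the last two kinds \eqref{eq:intro} still holds modulo $\ell^{r-e}$, with $e$ independent of $\pi$. If one uses instead the period
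$$
\Omega_\pi=L^S(1,\pi,\Ad)/\eta_\pi,
$$
where $\eta_\pi$ measures the adjoint Selmer group of $\pi$, then nothing is lost at these primes and no regularity is needed: the normalized values form an element of the Hecke algebra (Thm.\,\ref{thm:hecke}). Two restrictions remain. The congruent representations must be polarized, and the second factor must have rank $n-1$, or rank $1$ in the symplectic case. In particular the theorem of \cite{NR} is not a special case of ours.

\smallskip

The proof has three steps. First, the cycles of Flicker and of Friedberg--Jacquet are dual to integral classes in the lowest cuspidal degree. Only polarized representations occur in these classes, with coefficients proportional to $1/L^S(1,\pi,\Ad)$. The underlying rational statements are in \cite{GHL,GR}. The use of such cycles to bound congruence ideals is due to Hida \cite{Hi}; see also Tilouine--Urban \cite{TU}, Ricoul \cite{Ri}, and the work of Balasubramanyam and Tilouine described in \cite{Ri}. Second, a presentation of the Galois deformation ring gives, by a construction going back to Tate \cite[Appendix]{MR}, integral multiples of the projectors onto the various $\pi$ which are congruent whenever the representations are. Applied to the cycle they give congruent eigenclasses. Third, we show that these eigenclasses do not become divisible by $\ell$ as the level grows. The growth of the Selmer group is bounded by the Euler factors of $L(1,\pi_0,\Ad)$, as in Wiles \cite{Wi}. The Euler factors of the other $L$-functions are handled by twisting with all characters of $\ell$-power order modulo one auxiliary prime. This last step takes the place of Ihara's lemma.

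\section{Preliminaries}

\subsection{Basic notations}
Let $n\ge2$. We treat two cases together.
\begin{itemize}
\item[(U)] $F$ is a CM field with maximal totally real subfield $F^+$ and complex conjugation $c$.
\item[(S)] $F=F^+=\Q$, $c=1$, and $n=2a$ is even.
\end{itemize}
Let $G=\GL_n/F$. Let $N$ be its upper triangular unipotent subgroup, and let $P\supset\GL_{n-1}$ be the subgroup of matrices with last row $(0,\dots,0,1)$. For a prime $p$ put $G_p=G(F\otimes\Q_p)$, and similarly for subgroups. Let $K_p(m)\subset G_p$ be the principal congruence subgroup of level $p^m$, so that $K_p(0)$ is maximal compact.

Let $\psi_\Q$ be the standard character of $\A_\Q/\Q$. In case (S) put $z=1$, and in case (U) fix a nonzero algebraic integer $z\in F$ with $z^c=-z$. Put $\psi(x)=\psi_\Q(\mathrm{Tr}\,zx)$, and view $\psi$ as a character of $N$ in the usual way. Let $S_F$ be the set of primes dividing $2\,\mathrm{disc}(F)\,\mathrm N_{F/\Q}(z)$. The letters $S,S',S_0,S_1$ denote finite sets of primes which contain $S_F$ and do not contain $\ell$. In $L^S$ the factors above $S$ and $\infty$ are omitted.

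Given $\ell$, we identify $\C$ with $\overline\Q_\ell$. Let $\cO\subset\C$ be the valuation ring, with $\val(\ell)=1$. A congruence modulo $\ell^r$ means that the difference has valuation at least $r$. A statement holds for \emph{almost all} $\ell$ if it holds for all but finitely many $\ell$ and for every such identification.

\subsection{Sheaves and cohomology}
Fix a dominant weight $\mu=(\mu_{\sigma,i})_{\sigma:F\to\C,\,1\le i\le n}$ whose representation $V=V_\mu$ satisfies $V^c\cong V^\vee$. In every algebraic representation that occurs we fix, over the integers of a number field, a lattice stable under the group scheme. We scale all equivariant linear forms so that they are integral. These choices are independent of $\ell$.

An \emph{$S$-level} is a group $K=\prod K_p$ with $K_p=K_p(0)$ for $p\notin S$ and $K_p$ open in $K_p(2)$ for $p\in S$. Let $K_\infty$ be the identity component of the standard maximal compact subgroup of $G(F\otimes\R)$, and let $Z^+=\R_{>0}$ be embedded diagonally in the center. Then
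$$
X_K=G(F)\backslash G(\A_F)/K_\infty Z^+K
$$
is an oriented manifold of dimension $b+t$, where $b$ and $t$ are the lowest and highest cuspidal degrees. In case (U) they are $[F^+:\Q]\binom n2$ and $[F^+:\Q]\binom{n+1}2-1$. In case (S) they are $a^2$ and $a^2+a-1$.

Let $\Lambda_K$ be the image of $H^b(X_K,V_\cO)$ in $H^b(X_K,V_\C)$. By Poincar\'e duality it is the $\cO$-dual of $H^t_c(X_K,V_\cO^\vee)$. Its elements are called \emph{integral}, and \emph{primitive} if they are nonzero modulo the maximal ideal of $\cO$. These notions are unchanged on passing to a smaller $S$-level, because the index is prime to $\ell$. For $p\neq\ell$ the group ring $\cO[G_p]$ takes integral classes to integral classes of smaller level.

A cuspidal representation $\pi$ of $G(\A_F)$ has \emph{weight $\mu$} if $\pi_\infty\otimes V$ has nonzero $(\mathfrak g,K_\infty Z^+)$-cohomology. Then $\pi$ is unitary, and $\pi_\infty$ depends only on $\mu$. The cohomology of $\pi_\infty\otimes V$ in degree $b$, and that of $\pi_\infty^\vee\otimes V^\vee$ in degree $t$, are lines in case (U). In case (S) each is a sum of two lines, indexed by a sign $\epsilon$ through the action of the component group of $G(\R)$. We label them so that lines of equal sign are dual. In case (U) all signs are to be ignored. Fix generators of these lines, once and for all, in the archimedean Whittaker models. They give maps
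$$
\vartheta^\epsilon_\pi:\cW(\pi_f,\psi)^K\to H^b_c(X_K,V_\C),\qquad
\check\vartheta^\epsilon_\pi:\cW(\pi_f^\vee,\psi^{-1})^K\to H^t_c(X_K,V^\vee_\C).
$$

\subsection{Polarized representations}\label{sec:polarized}
Put $(\mathsf D,\Ad)=(\mathrm{As}^{(-1)^{n-1}},\mathrm{As}^{(-1)^n})$ in case (U), and $(\mathsf D,\Ad)=(\wedge^2,\Sym^2)$ in case (S). A cuspidal $\pi$ of weight $\mu$ is \emph{polarized} if $\pi^c\cong\pi^\vee$ and $L^S(s,\pi,\mathsf D)$ has a pole at $s=1$. In case (U) the first condition implies the second \cite[\S6]{GHL}. We have
\begin{equation}\label{eq:factor}
L^S(s,\pi\times\pi^c)=L^S(s,\pi,\mathsf D)\,L^S(s,\pi,\Ad),
\end{equation}
and neither factor vanishes at $s=1$ \cite{Sh}. So a pole of $L^S(s,\pi,\mathsf D)$ at $1$ is simple, it forces $\pi^c\cong\pi^\vee$, and $L^S(1,\pi,\Ad)$ is then finite and nonzero.

Every cohomological cuspidal representation $\pi$ of a general linear group over $F$ has an $\ell$-adic Galois representation $\rho_\pi$, which matches $\pi$ above the primes $p\ne\ell$ at which $F$ and $\pi$ are unramified \cite{HLTT,Sc}. For polarized $\pi$, local-global compatibility holds at all places \cite[\S2.1]{BLGGT}. If moreover $\rho_\pi$ is irreducible, it comes from an odd homomorphism from $G_{F^+}$ to the group $\mathcal G_n$ of \cite{CHT} in case (U), and to $\mathrm{GSp}_n$ in case (S), with multiplier independent of $\pi$ \cite{BC}. Let $\ad\,\rho_\pi$ be the adjoint action of $G_{F^+}$ on $\mathfrak{gl}_n$ or $\mathfrak{sp}_n$, respectively. It is self-dual, and its partial $L$-function is $L^S(s,\pi,\Ad)$.

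Fix a polarized $\pi_0$ and a set $S_0$ outside of which it is unramified. Call $\ell$ \emph{good} if
$$
\ell\notin S_0,\qquad \ell>4\max|\mu_{\sigma,i}|+2n+2,\qquad
\bar\rho_{\pi_0}|_{G_{F(\zeta_\ell)}}\ \text{is absolutely irreducible}.
$$
From now on $\ell$ is good and $S\supset S_0$. Let $\cP_S$ be the set of polarized $\pi$ of weight $\mu$, unramified outside $S$, with $\bar\rho_\pi\cong\bar\rho_{\pi_0}$. The Swan conductors of such a $\pi$ are those of $\pi_0$, so its conductor is bounded and $\cP_S$ is finite. Let $\T_S\subset\prod_{\pi\in\cP_S}\cO$ be the $\cO$-algebra generated by the Hecke eigenvalues outside $S\cup\{\ell\}$. We write $\pi\equiv\pi'\pmod{\ell^r}$ if all these eigenvalues are congruent.

Let $\fm$ be the maximal ideal attached to $\bar\rho_{\pi_0}$ in the Hecke algebra of $G$ outside $S\cup\{\ell\}$. Since $\bar\rho_{\pi_0}$ is irreducible, the cohomology of the Borel--Serre boundary vanishes after localizing at $\fm$. This is \cite[Thm.\,4.2]{NT16}. It uses the Galois representations attached to torsion classes in \cite{Sc}, and through them the endoscopic classification. (In case (S), twisting by an odd quadratic character exchanges the two signs.) Thus
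\begin{equation}\label{eq:boundary}
H^\bullet_c(X_K,V_\cO)_\fm=H^\bullet(X_K,V_\cO)_\fm .
\end{equation}
Over $\C$ this space lies in the inner cohomology, which is represented by the discrete spectrum. Residual representations have reducible Galois representations. So the space is the sum of the contributions of the cuspidal $\pi$ with $\bar\rho_\pi\cong\bar\rho_{\pi_0}$, polarized or not.

\subsection{Depleted vectors and canonical periods}\label{sec:depleted}
For an open subgroup $J$ of $P_p\cap K_p(0)$, let $f_J$ be the function on $P_p$ supported on $N_pJ$ with $f_J(xk)=\psi(x)$ for $x\in N_p$, $k\in J$. Restriction to $P_p$ is injective on the Whittaker model of an irreducible generic representation, and its image contains every $f_J$ \cite{BZ}.

For $\pi\in\cP_S$, let $W^S_\pi\in\cW(\pi_f,\psi)$ be the normalized spherical vector outside $S$, and the vector restricting to $f_{P_p\cap K_p(0)}$ at each $p\in S$. For a modular form this amounts to deleting the Fourier coefficients whose index has a prime factor in $S$. A \emph{canonical period} is a number $\per^{\epsilon,S}(\pi)\in\C^\times$ such that
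$$
x^\epsilon_\pi=\vartheta^\epsilon_\pi(W^S_\pi)/\per^{\epsilon,S}(\pi)
$$
is primitive. It is unique up to $\cO^\times$.

\subsection{Critical values}\label{sec:critical}
Let $\tau$ be a cohomological cuspidal representation of $\GL_{n-1}(\A_F)$ of weight $\nu$, unramified at $\ell$. An integer $j$ is \emph{balanced} if
$$
\mathrm{Hom}_{\GL_{n-1}}(V_\mu\otimes V_\nu,\ \mathrm N_{F/\Q}{\det}^j)\neq0 .
$$
If there is such a $j$, then the critical points of $L(s,\pi\times\tau)$ are exactly the $\frac12+j$ with $j$ balanced \cite[Thm.\,2.21]{Ra16}.

Let $W_\tau\in\cW(\tau_f,\psi^{-1})$ be the new vector, translated at $S_F$ and scaled so that $W_\tau(1)=1$. Let $\per(\tau)$ be any number such that the class of $W_\tau/\per(\tau)$ in the lowest cuspidal degree is defined over $\overline\Q$ and is integral, at a level which is maximal outside $S_F$ and the ramification of $\tau$. One such number serves for almost all $\ell$, and we use it in statements about almost all $\ell$.

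In case (S) we also consider Dirichlet characters $\chi$ of conductor prime to $\ell$, and the critical points $\frac12+i$, $|i|\le\mu_a$, of $L(s,\pi\otimes\chi)$. Let $S'\supset S$ contain the ramification of $\tau$ and $\chi$. Put
$$
\cA^{S'}(\pi)=\gamma\,\frac{L^{S'}(\frac12+j,\pi\times\tau)}{\per(\tau)},\qquad
\cB^{S'}(\pi)=\begin{cases}\gamma'&\text{in case (U)},\\ \gamma'\,L^{S'}(\frac12+i,\pi\otimes\chi)&\text{in case (S)}.\end{cases}
$$
The nonzero constants $\gamma$ and $\gamma'$ are defined in Sect.\,\ref{sec:symbols}. Apart from $F$ and $\mu$, they depend only on $(\tau_\infty,j)$ and $(\chi_\infty,i)$, respectively. In case (S) these pairs also determine signs $\epsilon(\tau,j)$ and $\epsilon(\chi,i)$, each of which changes under a twist by an odd character.

Let $\Delta$ be a quotient of odd order of $(\Z/q)^\times$, for a prime $q\in S'$. We write $\cA^{S'}_\Delta(\pi)$ and $\cB^{S'}_\Delta(\pi)$ for the elements of $\C[\Delta]$ whose values at a character $\theta$ of $\Delta$ are given by the same formulas, with the $L$-functions twisted by $\theta\circ\mathrm N_{F/\Q}$ and nothing else changed.

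The regularity hypothesis of the introduction is the following.
\begin{itemize}
\item[(R)] Some cohomological cuspidal $\tau_0$ on $\GL_{n-1}$ has at least two balanced integers.
\end{itemize}
By the branching law and the existence of cuspidal cohomology in pure weights \cite{BR}, it holds if consecutive entries of $\mu$ differ by at least $1$ in case (U), and by at least $2$ in case (S).

\section{Hecke algebras and deformation rings}

\subsection{A presentation}
Let $O\subset\cO$ be the ring of integers of a sufficiently large finite extension $E$ of $\Q_\ell$. Let $R_S$ be the universal deformation ring over $O$ of the $\mathcal G_n$-valued or $\mathrm{GSp}_n$-valued representation $\bar\rho_{\pi_0}$, for deformations with fixed multiplier which are unramified outside $S\cup\{\ell\}$ and Fontaine--Laffaille above $\ell$. No condition is imposed at $S$. For some $g\ge0$,
\begin{equation}\label{eq:presentation}
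R_S\cong O[[X_1,\dots,X_g]]/(f_1,\dots,f_g).
\end{equation}
This is the usual count of generators and relations \cite[\S\S2.2--2.3]{CHT}, \cite[\S4]{BG}. Indeed, the Fontaine--Laffaille condition is smooth \cite[\S2.4.1]{CHT}, \cite{LTXZZ}, \cite[\S5]{Bo}. Its contribution cancels that of the real places, because the weights are distinct and the representation is odd. The groups $H^0(\ad\,\bar\rho_{\pi_0})$ and $H^0(\ad\,\bar\rho_{\pi_0}(1))$ vanish because $\ell$ is good.

Each $\pi\in\cP_S$ gives a homomorphism $R_S\to O$, with kernel $\mathfrak p_\pi$. By Carayol's lemma and Schur's lemma, $R_S$ is topologically generated by traces of Frobenius elements of $G_F$ (cf.\ \cite[Lem.\,2.1.12]{CHT}). Hence $\T_S$ is the image of $R_S\otimes_O\cO$. The module $\mathfrak p_\pi/\mathfrak p_\pi^2$ is Pontryagin dual to the Selmer group
$$
\Sel_S(\pi)\subset H^1(G_{F^+},\ad\,\rho_\pi\otimes E/O)
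$$
of classes which are unramified outside $S\cup\{\ell\}$ and Fontaine--Laffaille above $\ell$. Put
$$
\eta^S_\pi=\det\Big(\frac{\partial f_i}{\partial X_k}\Big)(\pi)\in O .
$$
The Jacobian matrix presents $\mathfrak p_\pi/\mathfrak p_\pi^2$, so $\eta^S_\pi$ generates its Fitting ideal.

\subsection{Congruent projectors}
Let $\mathbf 1_\pi\in\T_S\otimes\C$ be the idempotent of $\pi$.

\begin{lemma}\label{lem:diagonal}
The element $\delta=\sum_{\pi\in\cP_S}\eta^S_\pi\,\mathbf 1_\pi\otimes\mathbf 1_\pi$ lies in $\T_S\otimes_\cO\T_S$.
\end{lemma}

\begin{proof}
Write $f_i(X)-f_i(Y)=\sum_k a_{ik}(X,Y)(X_k-Y_k)$. Let $t_k\in\T_S$ be the image of $X_k$. Evaluating $\det(a_{ik})$ at $X_k=t_k\otimes1$, $Y_k=1\otimes t_k$ gives an element of $\T_S\otimes\T_S$. Its value at $(\pi,\pi)$ is $\eta^S_\pi$. If $\pi\ne\pi'$, the vector $(t_k(\pi)-t_k(\pi'))_k$ is nonzero by strong multiplicity one. It is killed by the matrix $(a_{ik}(\pi,\pi'))$, so the value at $(\pi,\pi')$ is zero.
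\end{proof}

\subsection{Adjoint Selmer groups}

\begin{lemma}\label{lem:selmer}
\hfill
\begin{enumerate}
\item[(a)] $\eta^S_\pi\ne0$ for all $\pi\in\cP_S$, so that $\Omega^S_\pi:=L^S(1,\pi,\Ad)/\eta_\pi^S$ is defined.
\item[(b)] $\Omega^S_{\pi_0}/\Omega^{S_0}_{\pi_0}\in\cO$.
\item[(c)] $\eta^{S_0}_{\pi_0}$ is a unit for almost all good $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\ell>2(n+1)$, the image of $G_{F(\zeta_\ell)}$ is adequate \cite[\S2.1]{BLGGT}.

(a) Under this hypothesis the Bloch--Kato group $H^1_f(F^+,\ad\,\rho_\pi)$ vanishes \cite[Thm.\,A]{Al}. In case (S) we apply this to the base change of $\pi$ to an imaginary quadratic field ramified at a new prime, whose adjoint representation contains $\ad\,\rho_\pi$. Above $S$ one has $H^1=H^1_f$, because $\pi$ is generic. So $\Sel_S(\pi)$ is finite.

(b) Put $M=\ad\,\rho_{\pi_0}\otimes E/O$. Restriction to inertia embeds $\Sel_S(\pi_0)/\Sel_{S_0}(\pi_0)$ in
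$$
\bigoplus_v H^1(I_v,M)^{\mathrm{Frob}_v}=\bigoplus_v M(-1)^{\mathrm{Frob}_v},
$$
where $v$ runs over the places of $F^+$ above $S\setminus S_0$. By self-duality, the summand at $v$ has the same order as $O/L_v(1,\pi_0,\Ad)^{-1}O$. So $\eta^S_{\pi_0}$ divides $\eta^{S_0}_{\pi_0}\prod_vL_v(1,\pi_0,\Ad)^{-1}$, which is the claim.

(c) We first recall why $R_{S_0}$ is finite over $O$. By the argument of \cite[Lem.\,1.2.3]{BLGGT}, this can be checked after a solvable base change which preserves the residual image. So we may assume that $F$ is CM and that all places above $S_0\cup\{\ell\}$ split over $F^+$. The local lifting rings above $S_0$ are $O$-flat \cite{Sho}. Hence $\mathrm{Spec}\,R_{S_0}$ is covered by the finitely many closed subschemes obtained by choosing a component of the generic fibre of each. Every one of these has an automorphic point \cite[Thm.\,4.4.1]{BLGGT}, and is therefore finite over $O$ \cite[Thm.\,2.3.2]{BLGGT}.

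By \eqref{eq:presentation}, $R_{S_0}$ is then also flat. By automorphy lifting \cite[Thm.\,4.2.1]{BLGGT}, together with descent to $\Q$ in case (S), each of its $\overline\Q_\ell$-points comes from a cuspidal representation of $G(\A_F)$ of weight $\mu$. This representation is unramified outside $S_0$ and has the Swan conductors of $\pi_0$. It thus belongs to a finite list which is independent of $\ell$. For almost all $\ell$ no other member of the list is congruent to $\pi_0$. Then $R_{S_0}[1/\ell]$ has a single point, which is reduced by (a). Hence $R_{S_0}=O$.
\end{proof}

\section{Computing modular symbols on some special vectors}\label{sec:symbols}

In this section $\approx$ denotes equality up to a product of integral powers of the primes in $S'$, independent of $\pi$, of the vector, and of the character of $\Delta$. Such a factor is a unit. We use freely that cuspidal classes are represented by rapidly decreasing forms, so that their integrals over the cycles below are period integrals of cusp forms. In these integrals the Haar measure gives volume $1$ to the level subgroup of the cycle.

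\subsection{The Rankin--Selberg symbol}

\begin{proposition}\label{prop:RS}
Let $K$ be an $S$-level and $\epsilon=\epsilon(\tau,j)$. There is an $\cO$-linear map $\beta:(\Lambda_K)_\fm\to\cO[\Delta]$ such that, for all $\pi\in\cP_S$ and $W\in\cW(\pi_f,\psi)^K$,
$$
\beta(\vartheta^\epsilon_\pi(W))=\cA^{S'}_\Delta(\pi)\,W(1).
$$
\end{proposition}

\begin{proof}
Choose $m\ge2$ so that $K_p(m)\cap\GL_{n-1}$ fixes $W_\tau$ for all $p\in S'$. Let $u$ be the product over $p\in S'$ of the operators of Lem.\,\ref{lem:kirillov} for $J=P_p\cap K_p(m)$. Let $Y$ be the locally symmetric space of $\GL_{n-1}$ at a sufficiently small $S'$-level, formed without dividing by $\R_{>0}$. It maps properly to the locally symmetric space of $G$, and its dimension is the sum of the two lowest cuspidal degrees. The norm of the determinant gives a locally constant map $Y\to\Delta$.

By \eqref{eq:boundary}, a class $x\in(\Lambda_K)_\fm$ comes from integral cohomology with compact supports. Restrict $ux$ to $Y$, multiply by the class of $W_\tau/\per(\tau)$, apply the linear form $V_\mu\otimes V_\nu\to\mathrm N_{F/\Q}\det^j$, and integrate over the fibres of $Y\to\Delta$. The result $\beta(x)$ lies in $\cO[\Delta]$.

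For $x=\vartheta^\epsilon_\pi(W)$, the value of $\beta(x)$ at $\theta$ is a global Rankin--Selberg integral for $\pi\times(\tau\otimes\theta)$ at $s=\frac12+j$; see \cite[\S2.5]{Ra16}. It factors into local integrals. Those outside $S'$ give the partial $L$-function. Those at $S'$ give $\approx W(1)$, by Lem.\,\ref{lem:local}(a). The archimedean factor is a finite constant $\gamma$ which depends only on $\mu,\tau_\infty,j$ and $\epsilon$. By Sun's theorem \cite{Su17} it is nonzero in case (U). In case (S) it is nonzero for exactly one sign, which defines $\epsilon(\tau,j)$. Finally rescale $\beta$ by a unit.
\end{proof}

\subsection{The period which detects polarized representations}\label{sec:period}
In case (U) let $H=\GL_n/F^+$. Let $\xi=\omega^{n-1}\circ\det$, where $\omega$ is the quadratic character of $F/F^+$. Let $H$ act on the row space $\mathsf X=(F^+)^n$.

In case (S) embed $L=\GL_a\times\GL_a$ in $G$, with the first factor acting on the odd coordinates and the second on the even ones. For $X\in M_a$ let $\mathsf n(X)$ be the unipotent matrix with entry $X_{kl}$ in position $(2k-1,2l)$. Let $H$ be the Shalika group of elements $h=\mathsf n(X)(g,g)$. Put $\xi(h)=\psi(\mathrm{tr}X)$, and let $h$ act on $\mathsf X=\Q^a$ through $g$.

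In both cases let $x_0$ be the last basis vector of $\mathsf X$. Its stabilizer is $H\cap P$. Let $|h|$ be the modulus of $h$ on $\mathsf X(\A_{F^+})$. For a cuspidal $\pi$ of weight $\mu$, a form $\varphi\in\pi^\vee$ and a Schwartz function $\Phi$, put
\begin{gather*}
\mathsf P(\varphi)=\int_{Z^+H(F^+)\backslash H(\A_{F^+})}\varphi(h)\xi(h)\,dh,\\
I(s)=\int_{H(F^+)\backslash H(\A_{F^+})}\varphi(h)\xi(h)\sum_{0\ne x\in\mathsf X}\Phi(xh)\,|h|^s\,dh .
\end{gather*}
The following facts are proved in \cite{Fl,FZ} in case (U), and in \cite{JS90} in case (S). The residue of $I(s)$ at $1$ is a fixed positive multiple of $\widehat\Phi(0)\mathsf P(\varphi)$. For $\Re s\gg0$, $I(s)$ is the product of the local integrals
\begin{equation}\label{eq:localH}
\int_{(N\cap H)\backslash H}W(h)\,\xi(h)\,\Phi(x_0h)\,|h|^s\,dh
\end{equation}
of the $\psi^{-1}$-Whittaker function of $\varphi$. These converge near $s=1$, and for unramified data they are the Euler factors of $L(s,\pi^\vee,\mathsf D)$. Finally, $\mathsf P$ is nonzero on $\pi^\vee$ if and only if $\pi$ is polarized.

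Fix $\Phi_\infty$ with $\widehat\Phi_\infty(0)\ne0$. Taking residues gives $\mathsf P=\mathsf P_\infty\otimes\mathsf P_f$. Here $\mathsf P_\infty$ is a nonzero continuous equivariant form on the Whittaker model of $\pi_\infty^\vee$, and it depends only on $\mu$.

Fix $m\ge2$ so that $\xi$ is trivial on $H\cap K_p(m)$ for all $p\in S$. For $\pi\in\cP_S$, let $\check W_\pi\in\cW(\pi_f^\vee,\psi^{-1})$ be normalized and spherical outside $S$, and restrict to $\overline f_{P_p\cap K_p(m)}$ at $p\in S$. Choose $m'\ge m$ so that all the $\check W_\pi$ are fixed by $K_p(m')$. Let $K$ be the $S$-level with
$$
K_p=(P_p\cap K_p(m))\,K_p(m')\qquad(p\in S).
$$
It fixes every $\check W_\pi$. With the measures attached to $K$, Lem.\,\ref{lem:local}(b) gives
\begin{equation}\label{eq:Pf}
\mathsf P_f(\check W_\pi)\approx\Res_{s=1}L^S(s,\pi,\mathsf D).
\end{equation}
The same argument applies to the Rankin--Selberg integral for $\GL_n\times\GL_n$, whose residue is the Petersson product \cite{JS81}. With Lem.\,\ref{lem:local}(c) it computes the Poincar\'e pairing: for $W\in\cW(\pi_f,\psi)^K$,
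\begin{equation}\label{eq:pairing}
\langle\vartheta^\epsilon_\pi(W),\check\vartheta^\epsilon_\pi(\check W_\pi)\rangle\approx\gamma_G\,W(1)\Res_{s=1}L^S(s,\pi\times\pi^\vee).
\end{equation}
The archimedean constant $\gamma_G$ is nonzero, because the pairing is perfect on cuspidal cohomology.

\subsection{An integral class supported on polarized representations}

\begin{proposition}\label{prop:cycle}
Let $K$ be as above and $\epsilon=\epsilon(\chi,i)$. There is a class
$$
\kappa=\sum_{\pi\in\cP_S}\vartheta_\pi^\epsilon(W_{\kappa,\pi})\ \in\ (\Lambda_K)_\fm[\Delta]
\qquad\text{with}\qquad
W_{\kappa,\pi}(1)=\frac{\cB^{S'}_\Delta(\pi)}{L^S(1,\pi,\Ad)} .
$$
\end{proposition}

\begin{proof}
We construct $\alpha:H^t_c(X_K,V_\cO^\vee)\to\cO[\Delta]$ such that, for every cuspidal $\pi$ of weight $\mu$,
\begin{equation}\label{eq:alpha}
\theta\big(\alpha(\check\vartheta^\epsilon_\pi(W))\big)=\gamma_H\,\mathsf P_f(W)\times
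\begin{cases}1&\text{in case (U)},\\ L^{S'}(\frac12+i,\pi^\vee\otimes\chi\theta)&\text{in case (S)},\end{cases}
\end{equation}
with an archimedean constant $\gamma_H\ne0$, and such that $\alpha$ vanishes on the other sign.

In case (U) the locally symmetric space of $H$ at level $K\cap H$ has dimension $t$ and maps properly to $X_K$. Restrict to it, apply the $H$-invariant form on $V^\vee$, multiply by the locally constant function $\xi$, and integrate, as in \cite[\S6]{GHL}. This gives \eqref{eq:alpha}, and $\gamma_H\ne0$ by Lem.\,\ref{lem:arch}.

In case (S) we use the locally symmetric space of $L$, which also has dimension $t$ and maps properly. Choose $k\ge m'$ so large that $\chi$ is trivial on $1+p^k\Z_p$ for all $p\in S'$. Let $u_p$ be the average of $\psi(\mathrm{tr}X)\,\mathsf n(X)$ over $X\in p^{-k}M_a(\Z_p)$, and put $u=\prod_{p\in S'}u_p$. For $g\in\GL_a(\A_\Q)$ we have $(g,1)\mathsf n(X)=\mathsf n(gX)(g,1)$. Hence
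\begin{equation}\label{eq:cutoff}
\mathsf P((g,1)u\varphi)=\mathsf P((g,1)\varphi)\prod_{p\in S'}\mathbf 1_{1+p^kM_a(\Z_p)}(g_p).
\end{equation}
Viewed as a finitely supported function on $G_p/K_p$, the operator $u_p$ is $\cO$-valued and invariant under
$$
J_p=\{(h_1,h_2)\in L\cap K_p:\ h_1\equiv h_2 \bmod p^k\}.
$$
So $u$ is an integral Hecke correspondence from level $K$ to a level which contains $J=\prod J_p$, where $J_p=L(\Z_p)$ for $p\notin S'$. To define $\alpha$, apply $u$, restrict to the space of $L$ at level $J$, and apply the $L$-equivariant form $V^\vee\to(\det h_1/\det h_2)^i$. Then multiply by $\chi(\det h_1/\det h_2)$ and by the image of $\det h_1/\det h_2$ in $\Delta$, and integrate.

On cuspidal classes the value at $\theta$ is a linear period. By \cite[Prop.\,2.3]{FJ} it is the value at $s=i$ of the continuation of
$$
\int_{\GL_a(\A_\Q)}\mathsf P((g,1)u\varphi)\,\chi\theta(\det g)\,|\det g|^s\,dg .
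$$
Since $J$ has volume $1$, the period $\mathsf P$ carries the measure attached to $K$, and $dg$ gives volume $1$ to $1+p^kM_a(\Z_p)$ for $p\in S'$. By \eqref{eq:cutoff} the primes in $S'$ contribute $1$. The other primes contribute the partial $L$-function \cite[Prop.\,3.2]{FJ}. The archimedean integral is finite at the critical point. On the cohomological vector it is nonzero for exactly one sign \cite[\S6.6]{GR}, \cite{Su19}, which defines $\epsilon(\chi,i)$. This proves \eqref{eq:alpha}.

By Poincar\'e duality $\alpha$ is an element of $\Lambda_K[\Delta]$. Let $\kappa$ be its $\fm$-component. It is cuspidal by Sect.\,\ref{sec:polarized}. Its $\pi$-component vanishes unless $\mathsf P$ is nonzero on $\pi^\vee$, so only members of $\cP_S$ occur. Pair $\kappa$ with $\check\vartheta^\epsilon_\pi(\check W_\pi)$, and compare \eqref{eq:pairing} with \eqref{eq:alpha}, \eqref{eq:Pf} and \eqref{eq:factor}. After rescaling $\kappa$ by a unit, this gives the formula for $W_{\kappa,\pi}(1)$, with $\gamma'=\gamma_H/\gamma_G$.
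\end{proof}

\section{Congruent cohomology classes}

\subsection{An eigenclass over the Hecke algebra}

\begin{proposition}\label{prop:family}
Let $\epsilon=\epsilon(\chi,i)$. For some $S$-level $K$ there is an element $y$ of $\T_S\otimes_\cO(\Lambda_K)_\fm[\Delta]$ whose specialization at each $\pi\in\cP_S$ is
$$
y_\pi=\frac{\cB^{S'}_\Delta(\pi)}{\Omega^S_\pi}\,\vartheta^\epsilon_\pi(W^S_\pi).
$$
\end{proposition}

\begin{proof}
Take $\kappa$ from Prop.\,\ref{prop:cycle}. Let $u$ be the product over $p\in S$ of the operators of Lem.\,\ref{lem:kirillov} for $J=P_p\cap K_p(0)$. Then $uW_{\kappa,\pi}=W_{\kappa,\pi}(1)W^S_\pi$ for every $\pi$. The Hecke operators act on $\kappa$ through $\T_S$. So $T\mapsto uT\kappa$ is an $\cO$-linear map from $\T_S$ to $(\Lambda_K)_\fm[\Delta]$, for a smaller $S$-level $K$. Apply it to the second factor of the element $\delta$ of Lem.\,\ref{lem:diagonal}.
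\end{proof}

\begin{corollary}\label{cor:groupring}
Suppose that $\epsilon(\tau,j)=\epsilon(\chi,i)$. Then
$$
\big(\cA_\Delta^{S'}(\pi)\,\cB^{S'}_\Delta(\pi)/\Omega^S_\pi\big)_{\pi\in\cP_S}\in\T_S[\Delta].
$$
Moreover each number $\cA^{S'}(\pi)\cB^{S'}(\pi)/L^S(1,\pi,\Ad)$ is algebraic.
\end{corollary}

\begin{proof}
Apply the map $\beta$ of Prop.\,\ref{prop:RS}, extended $\Delta$-linearly, to $y$. For trivial $\Delta$, the second number is the value of $\beta$ on the $\pi$-component of $\alpha$. The forms $\alpha$ and $\beta$, and the projection onto the $\pi$-component, are defined over $\overline\Q$.
\end{proof}

\subsection{A bound which is uniform in the level}

\begin{proposition}\label{prop:key}
Assume {\rm(R)} and fix a sign $\epsilon$. For each good $\ell$ at which $\tau_0$ is unramified there is a rational number $e\ge0$, equal to $0$ for almost all good $\ell$, such that the following hold for every $S\supset S_0$.
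\begin{enumerate}
\item[(a)] For some $S$-level $K$ there is $y\in\T_S\otimes(\Lambda_K)_\fm$ such that each $y_\pi$ is a multiple of $\vartheta_\pi^\epsilon(W^S_\pi)$, and $y_{\pi_0}$ is not divisible by $\ell^r$ for any $r>e$.
\item[(b)] The valuations of $\Omega^S_{\pi_0}/\Omega^{S_0}_{\pi_0}$ and of $\per^{\epsilon,S}(\pi_0)/\per^{\epsilon,S_0}(\pi_0)$ lie in $[0,e]$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the number $e$.} Fix primes $p_\pm\equiv\pm1\pmod4$ outside $S_0$ at which $\tau_0$ is unramified. If $\ell$ is one of them, use another pair. Let $\chi_\pm$ be the quadratic character of conductor $p_\pm$. Let $S_1$ consist of $S_0$, $p_+$, $p_-$ and the ramified primes of $\tau_0$.

Let $j$ be the largest balanced integer for $\tau_0$. Take for $\tau$ the twist of $\tau_0$ by $\chi_+\circ\mathrm N_{F/\Q}$ or by $\chi_-\circ\mathrm N_{F/\Q}$, chosen so that $\epsilon(\tau,j)=\epsilon$. In case (S), hypothesis (R) forces $\mu_a\ge1$. We then take $i=1$ and $\chi\in\{\chi_+,\chi_-\}$ with $\epsilon(\chi,1)=\epsilon$.

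The critical set is symmetric and has at least two points. So the $L$-values in $\cA^{S_1}(\pi_0)$ and $\cB^{S_1}(\pi_0)$ are taken at least $\frac12$ to the right of the center, and they are nonzero \cite{JS81,Sh}. Put
\begin{equation}\label{eq:e}
e=\val\left(\frac{\cA^{S_1}(\pi_0)\,\cB^{S_1}(\pi_0)}{L^{S_0}(1,\pi_0,\Ad)}\right)+\val(\eta^{S_0}_{\pi_0}).
\end{equation}
By Cor.\,\ref{cor:groupring}, $e\ge0$ and the first term is the valuation of a fixed nonzero algebraic number. With Lem.\,\ref{lem:selmer}(c) this shows that $e=0$ for almost all good $\ell$.

\smallskip
\emph{Step 2: an auxiliary prime.} For $p\notin S_1\cup\{\ell\}$, removing the Euler factors above $p$ multiplies $\cA_\Delta(\pi_0)\cB_\Delta(\pi_0)$ by $Q_p([p])$. Here $[p]$ is the class of $p$ in $\Delta$, and $Q_p$ is a polynomial with $Q_p(0)=1$ and degree at most $[F:\Q]n^2$. It is a product of characteristic polynomials of Frobenius elements on Tate twists of $\rho_{\pi_0}\otimes\rho_\tau$ and, in case (S), of $\rho_{\pi_0}\otimes\chi$. So we may assume that its coefficients lie in $O$.

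Let $\varpi$ be a uniformizer of $O$, and put $d=|S|\,[F:\Q]\,n^2$. Choose $k$ with $\val(\varpi^k)>e$. Then choose $M$ so large that
\begin{equation}\label{eq:M}
(1+X)^{\ell^M}-1\in(\varpi^k,X^{dk+1})\subset O[X].
\end{equation}
Let $F'$ be the Galois closure over $\Q$ of the extension of $F(\zeta_{\ell^M})$ cut out by $\bar\rho_{\pi_0}$ and $\bar\rho_{\tau_0}$. We claim that there is a prime $q\notin S\cup S_1$ such that
\begin{itemize}
\item $q$ splits completely in $F'$, and $\chi_+(q)=\chi_-(q)=-1$;
\item no $p\in S\setminus S_1$ is an $\ell$-th power modulo $q$.
\end{itemize}
Consider $F'$, the quadratic fields of $\chi_\pm$, and the fields $\Q(\zeta_\ell,p^{1/\ell})$ for $p\in S\setminus S_1$. Each of the primes $p_\pm$ and $p\in S\setminus S_1$ ramifies in its own field and in none of the others. So a product of inertia elements at these primes is trivial on $F'$ and nontrivial on each of the other fields. Chebotarev's theorem gives $q$.

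Let $\Delta$ be the quotient of $(\Z/q)^\times$ of order $\ell^M$. By the first condition, $Q_q(1)$ is congruent to a power of $2$ modulo $\varpi$, and so is a unit. By the second, every $p\in S\setminus S_1$ generates $\Delta$.

\smallskip
\emph{Step 3: the Euler factors.} Put $S'=S\cup S_1\cup\{q\}$ and
$$
\Theta=\frac{\cA_\Delta^{S_1\cup\{q\}}(\pi_0)\,\cB_\Delta^{S_1\cup\{q\}}(\pi_0)}{\Omega^{S_0}_{\pi_0}},\qquad
Q=\prod_{p\in S\setminus S_1}Q_p([p]).
$$
By Cor.\,\ref{cor:groupring} for $S_0$, we have $\Theta\in\cO[\Delta]$. Its augmentation has valuation $e$, because $Q_q(1)$ is a unit. We claim that
\begin{equation}\label{eq:claim}
Q\,\Theta=\cA^{S'}_\Delta(\pi_0)\,\cB^{S'}_\Delta(\pi_0)/\Omega^{S_0}_{\pi_0}\quad\text{has a coefficient of valuation at most }e.
\end{equation}
Write $O[\Delta]=O[X]/((1+X)^{\ell^M}-1)$. For $p\in S\setminus S_1$, the element $[p]-1$ is $X$ times a unit, and $Q_p$ is nonzero modulo $\varpi$. So $Q$ is congruent modulo $\varpi$ to $X^{d'}$ times a unit, with $d'\le d$. Hence $X^{dk}\in(Q,\varpi^k)$.

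Let $\mathfrak a\subset\cO$ be the ideal of elements of valuation greater than $e$. If \eqref{eq:claim} failed, then $X^{dk}\Theta$ would lie in $\mathfrak a\cO[\Delta]$. By \eqref{eq:M} there is a homomorphism $\cO[\Delta]\to(\cO/\mathfrak a)[X]/(X^{dk+1})$. It sends $X^{dk}\Theta$ to $X^{dk}$ times the augmentation of $\Theta$, which is not zero. This proves \eqref{eq:claim}.

\smallskip
\emph{Step 4: conclusion.} Let $y$ be given by Prop.\,\ref{prop:family} for $S$, $S'$ and $\Delta$. Then
$$
Q\,\Theta=(\Omega^S_{\pi_0}/\Omega^{S_0}_{\pi_0})\,\beta(y_{\pi_0}).
$$
Both factors on the right are integral, by Lem.\,\ref{lem:selmer}(b) and Prop.\,\ref{prop:RS}. By \eqref{eq:claim}, neither is divisible by $\ell^r$ with $r>e$. This proves the first half of (b). It also shows that the coefficient in $y$ of a suitable element of $\Delta$ satisfies (a).

By Lem.\,\ref{lem:kirillov}, an integral operator takes $W^{S_0}_{\pi_0}$ to $W^S_{\pi_0}$. So the first factor in
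$$
Q\,\Theta=\frac{\per^{\epsilon,S}(\pi_0)}{\per^{\epsilon,S_0}(\pi_0)}\cdot
\frac{\cA^{S'}_\Delta(\pi_0)}{\per^{\epsilon,S}(\pi_0)}\cdot
\frac{\cB^{S'}_\Delta(\pi_0)\,\per^{\epsilon,S_0}(\pi_0)}{\Omega^{S_0}_{\pi_0}}
$$
is integral. The second is integral by Prop.\,\ref{prop:RS}, and the third by Prop.\,\ref{prop:family} for $S_0$. Now \eqref{eq:claim} gives the second half of (b).
\end{proof}

In case (S), let $e$ from now on be the larger of the numbers \eqref{eq:e} for the two signs. Let $\cP_S^e$ be the set of $\pi\in\cP_S$ which are congruent to $\pi_0$ modulo $\ell^r$ for some $r>e$. If $e=0$, then $\cP^e_S=\cP_S$.

\begin{theorem}\label{thm:classes}
Under the hypotheses of Prop.\,\ref{prop:key}, the canonical periods of the members of $\cP_S^e$ can be chosen so that, for all $\pi,\pi'\in\cP^e_S$ and $r>e$,
$$
\pi\equiv\pi'\pmod{\ell^r}\quad\Longrightarrow\quad x^\epsilon_\pi\equiv x^\epsilon_{\pi'}\pmod{\ell^{r-e}\Lambda_K}.
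$$
\end{theorem}

\begin{proof}
Take $y$ from Prop.\,\ref{prop:key}(a). Since it has coefficients in $\T_S$, the congruence $\pi\equiv\pi'$ implies $y_\pi\equiv y_{\pi'}$ modulo $\ell^r$. Let $e'\le e$ be such that $\ell^{-e'}y_{\pi_0}$ is primitive. Then $\ell^{-e'}y_\pi$ is primitive for every $\pi\in\cP^e_S$. Take it for $x^\epsilon_\pi$.
\end{proof}

\section{The main theorems on congruences for the critical values}

\subsection{Summary of notations}
We are in case (U) or (S). The representation $\pi_0$ is polarized, of weight $\mu$, and unramified outside $S_0$. The prime $\ell$ is good, and $S\supset S_0$ is arbitrary. The set $\cP_S$ is the congruence class of $\pi_0$ among polarized representations of weight $\mu$ which are unramified outside $S$. The quantities $\cA^{S'}(\pi)$ and $\cB^{S'}(\pi)$ of Sect.\,\ref{sec:critical} are the critical values of $\pi\times\tau$ and, in case (S), of $\pi\otimes\chi$, multiplied by constants independent of $\pi$. In case (U), $\cB^{S'}(\pi)$ is a constant.

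\subsection{The main results}

\begin{theorem}\label{thm:hecke}
Let $\ell$ be any good prime. In case (S) suppose that $\epsilon(\tau,j)=\epsilon(\chi,i)$. Then the numbers
$$
\eta^S_\pi\,\frac{\cA^{S'}(\pi)\,\cB^{S'}(\pi)}{L^S(1,\pi,\Ad)}\qquad(\pi\in\cP_S)
$$
are the eigenvalues of one element of $\T_S$. In particular they are integral, and they are congruent modulo $\ell^r$ whenever the representations are.
\end{theorem}

\begin{proof}
This is Cor.\,\ref{cor:groupring} with $\Delta$ trivial.
\end{proof}

\begin{theorem}\label{thm:main}
Assume {\rm(R)}, and let $\ell$ be a good prime at which $\tau_0$ is unramified. There is a number $e\ge0$, independent of $S$ and equal to $0$ for almost all good $\ell$, with the following property. Let $\pi,\pi'\in\cP_S^e$ be congruent modulo $\ell^r$, with $r>e$, and choose the canonical periods as in Thm.\,\ref{thm:classes}.
\begin{enumerate}
\item[(i)] For every $\tau$ unramified at $\ell$, every balanced $j$, and $\epsilon=\epsilon(\tau,j)$,
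$$
\frac{\cA^{S'}(\pi)}{\per^{\epsilon,S}(\pi)}\equiv\frac{\cA^{S'}(\pi')}{\per^{\epsilon,S}(\pi')}\pmod{\ell^{r-e}}.
$$
\item[(ii)] In case (S) put $\mathsf q^{\epsilon,S}(\pi)=\Omega^S_\pi/\per^{\epsilon,S}(\pi)$. For every $\chi$ of conductor prime to $\ell$, every $i$ with $|i|\le\mu_a$, and $\epsilon=\epsilon(\chi,i)$,
$$
\frac{\cB^{S'}(\pi)}{\mathsf q^{\epsilon,S}(\pi)}\equiv\frac{\cB^{S'}(\pi')}{\mathsf q^{\epsilon,S}(\pi')}\pmod{\ell^{r-e}}.
$$
\end{enumerate}
All these numbers lie in $\cO$.
\end{theorem}

\begin{proof}
The two sides of (i) are $\beta(x^\epsilon_\pi)$ and $\beta(x^\epsilon_{\pi'})$, so (i) follows from Thm.\,\ref{thm:classes}. Let $z_\pi$ and $z_{\pi'}$ be the two sides of (ii). The element $y$ of Prop.\,\ref{prop:family} satisfies $y_\pi=z_\pi x^\epsilon_\pi$, so $z_\pi\in\cO$. Moreover
$$
(z_\pi-z_{\pi'})\,x^\epsilon_\pi=(y_\pi-y_{\pi'})-z_{\pi'}(x^\epsilon_\pi-x^\epsilon_{\pi'})
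$$
is divisible by $\ell^{r-e}$, and $x_\pi^\epsilon$ is primitive.
\end{proof}

\subsection{Ratios of critical values}
Write $\mathbf L^S=L_\infty L^S$. In case (U) fix $\tau$ and $j$ such that $j$ and $j+1$ are balanced. In case (S) fix $\chi$ and $i$ with $0\le i\le\mu_a-2$. Let $S_0$ contain the ramification of $\tau$ or $\chi$. In the two cases put
$$
\mathcal R^S(\pi)=\frac{\mathbf L^S(\frac12+j,\pi\times\tau)}{\mathbf L^S(\frac32+j,\pi\times\tau)},\qquad\text{respectively}\qquad
\mathcal R^S(\pi)=\frac{\mathbf L^S(\frac12+i,\pi\otimes\chi)}{\mathbf L^S(\frac52+i,\pi\otimes\chi)} .
$$

\begin{corollary}\label{cor:ratios}
Assume {\rm(R)}, and assume that the denominator of $\mathcal R^{S_0}(\pi_0)$ is nonzero. For almost all good $\ell$ the following holds. Let $S\supset S_0$ be any set such that the Euler factors of that denominator at $S\setminus S_0$ are $\ell$-adic units. Then $\mathcal R^S(\pi)$ is defined and lies in $\cO$ for all $\pi\in\cP_S$, and
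$$
\pi\equiv\pi'\pmod{\ell^r}\quad\Longrightarrow\quad\mathcal R^S(\pi)\equiv\mathcal R^S(\pi')\pmod{\ell^r}.
$$
\end{corollary}

\begin{proof}
We may assume that $e=0$. Let $N^S(\pi)$ and $D^S(\pi)$ be the numerator and denominator, normalized as in Thm.\,\ref{thm:main} with $S'=S$. They involve the same sign and the same period.

First, $D^{S_0}(\pi_0)$ is a unit for almost all good $\ell$. To see this in case (U), multiply it by the integral number $\gamma'\per^{S_0}(\pi_0)/\Omega^{S_0}_{\pi_0}$. In case (S), multiply it by the integral number $\cA^{S_1}(\pi_0)/\per^{\epsilon,S_0}(\pi_0)$ from Step 1 of Prop.\,\ref{prop:key}, and by its own inverse Euler factors at $S_1\setminus S_0$. By Cor.\,\ref{cor:groupring}, the product is $\eta^{S_0}_{\pi_0}$ times a fixed nonzero algebraic number. So it is a unit for almost all good $\ell$, and then so is each factor.

By Prop.\,\ref{prop:key}(b) and the hypothesis on Euler factors, $D^S(\pi_0)$ is a unit as well. By Thm.\,\ref{thm:main}, every $D^S(\pi)$ is a unit, and the quotients $N^S(\pi)/D^S(\pi)$ satisfy the stated congruences. These quotients are algebraic by Cor.\,\ref{cor:groupring}. They equal $C\,\mathcal R^S(\pi)$, with an archimedean constant $C\ne0$ independent of $\pi$, $S$ and $\ell$.

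If all the $\mathcal R^S(\pi)$ vanish, there is nothing to prove. A nonzero $\mathcal R^S(\pi)$ is algebraic by the main theorem of \cite{Ra22} in case (U). In case (S) it is algebraic by two applications of \cite[Thm.\,7.21]{HR}, in which the relative periods cancel. Hence $C$ is algebraic, and it is a unit for almost all $\ell$.
\end{proof}

\subsection{Symmetric powers}

\begin{corollary}\label{cor:sym}
Let $f$ be a non-CM newform of even weight $k\ge4$ and trivial character, and let $m$ be odd. For almost all $\ell$ the following holds. Let $g$ be any newform of weight $k$, trivial character and level prime to $\ell$, with $a_p(g)\equiv a_p(f)\pmod{\ell^r}$ for all but finitely many $p$. Then $\Sym^mf$ and $\Sym^mg$ satisfy the congruences of Thm.\,\ref{thm:main} modulo $\ell^r$. In particular this applies to all critical values of $L^{S'}(s,\Sym^mg\otimes\chi)$.
\end{corollary}

\begin{proof}
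The symmetric powers of a non-CM newform are cuspidal \cite{NT21}. For $m$ odd they are polarized, with $n=m+1$ and $\mu_i=(n+1-2i)(k-2)/2$. For $\tau_0=\Sym^{m-1}f$, every $j$ with $|j|\le(k-2)/2$ is balanced, so (R) holds. By Ribet's large image theorem, the image of $\bar\rho_f$ contains $\mathrm{SL}_2(\mathbb F_\ell)$ for almost all $\ell$. So almost all $\ell$ are good, and $g$ is then not CM.
\end{proof}

For each such $\ell$, level raising gives infinitely many $g$ which are congruent to $f$. Even symmetric powers fall under case (U) after base change to an imaginary quadratic field.

\section{Some local calculations}

\subsection{An integral projector on Whittaker functions}
The following lemma is an integral form of a construction of Bernstein and Zelevinsky \cite{BZ}.

\begin{lemma}\label{lem:kirillov}
Let $K_p\subset G_p$ be a compact open subgroup, and let $J\subset P_p\cap K_p(0)$ be an open subgroup. There is an element $u$ of the group ring of $P_p$ over $\Z[1/p,\mu_{p^\infty}]$ such that $(uW)|_{P_p}=W(1)f_J$ for every $\psi$-Whittaker function $W$ fixed by $K_p$.
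\end{lemma}

\begin{proof}
We use induction on $n$. The case $n=1$ is trivial. Let $P'$ be the analogue of $P_p$ in $G'=\GL_{n-1}(F\otimes\Q_p)$. By induction there is $u'$ such that $(u'W)|_{P'}=W(1)f_{J\cap P'}$. Choose $m\geq1$ so that $K_p(m)$ fixes all the functions $u'W$, and so that $P_p\cap K_p(m)\subset J$.

For a column vector $x$ of length $n-1$, let $\mathsf u(x)\in N_p$ be the unipotent matrix with last column $(x,1)$. Right translation by $\mathsf u(x)$ multiplies the restriction of a Whittaker function to $G'$ by $\psi(v_gx)$, where $v_g$ is the last row of $g$. Let $\phi$ be the characteristic function of the rows congruent to $(0,\dots,0,1)$ modulo $p^m$. By Fourier inversion, there is a finite combination $u''$ of the $\mathsf u(x)$, with coefficients in $\Z[1/p,\mu_{p^\infty}]$, which multiplies each $(u'W)|_{G'}$ by $\phi(v_g)$.

The function $\phi(v_g)$ is the characteristic function of $P'(G'\cap K_p(m))$. Since $P_p=N_pG'$, we get
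$$
(u''u'W)|_{P_p}=W(1)f_{J'},\qquad J'=(J\cap P')(P_p\cap K_p(m)).
$$
The group $J'$ is open in $J$. The sum of the translates of $f_{J'}$ over $J/J'$ is $[N_p\cap J:N_p\cap J']\,f_J$, and this index is a power of $p$.
\end{proof}

\subsection{The evaluation at the finite places}
Let $m'\ge m\ge1$ and $J=P_p\cap K_p(m)$. Every Haar measure below gives some open pro-$p$ subgroup, and hence all of them, a volume in $p^\Z$. Let $\Phi$ be the characteristic function of the integral rows which are congruent to the last basis vector modulo $p^{m'}$. Then $\widehat\Phi(0)\in p^\Z$.

\begin{lemma}\label{lem:local}
Let $W$ and $\check W$ be Whittaker functions on $G_p$ for $\psi$ and $\psi^{-1}$. The following hold for all $s$, up to powers of $p$ which depend only on $m$, $m'$ and the measures.
\begin{enumerate}
\item[(a)] Suppose that $W|_{P_p}=f_J$. Let $W'$ be a $\psi^{-1}$-Whittaker function on $\GL_{n-1}$ fixed by $J\cap\GL_{n-1}$. Then the Rankin--Selberg integral of $W$ and $W'$ is $W'(1)$.
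\item[(b)] Suppose that $\check W|_{P_p}=\overline f_J$, that $\check W$ is fixed by $K_p(m')$, and that $\xi$ is trivial on $H\cap K_p(m)$. Then the integral \eqref{eq:localH} of $\check W$ is $1$.
\item[(c)] Let $\check W$ be as in {\rm(b)}, and let $W$ be fixed by $JK_p(m')$. Then the Rankin--Selberg integral of $W$, $\check W$ and $\Phi$ is $W(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) the integrand is supported on the image of $J\cap\GL_{n-1}$, where it equals $W'(1)$. In (c) the function $\Phi$ restricts the integral to $P_pK_p(m')$, and $\check W$ restricts it further to $N_pJK_p(m')$. There the integrand equals $W(1)$.

In (b) the function $\Phi$ restricts the integral to $(H\cap P_p)(H\cap K_p(m'))$. It is enough to show that
\begin{equation}\label{eq:intersection}
H\cap N_pK_p(m)=(H\cap N_p)(H\cap K_p(m)).
\end{equation}
For then the integrand is the characteristic function of the image of the pro-$p$ group $(H\cap J)(H\cap K_p(m'))$.

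Let $MU$ be the standard parabolic subgroup with blocks of size $1$ in case (U), and of size $2$ in case (S). Let $U^-$ be opposite to $U$. The group $H$ is the fixed group of an automorphism which preserves $U$, $M$ and $U^-$. This automorphism is $c$ in case (U), and conjugation by $\mathsf n(1)$ in case (S). An element of the left side of \eqref{eq:intersection} can be written as $u\,d\,u^-$, with
$$
u\in U,\qquad d\in(M\cap N_p)(M\cap K_p(m)),\qquad u^-\in U^-\cap K_p(m).
$$
The factorization is unique, so all three factors lie in $H$. The blocks of $d$ therefore have the form $(t)$ or $\left(\begin{smallmatrix}t&x\\0&t\end{smallmatrix}\right)$, and necessarily $t\equiv1\pmod{p^m}$. This proves \eqref{eq:intersection}.
\end{proof}

\subsection{At the infinite places}
The next lemma is the non-vanishing hypothesis of \cite[\S6]{GHL}; see also \cite{Su19}. We include a short proof.

\begin{lemma}\label{lem:arch}
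In case (U), $\gamma_H\ne0$.
\end{lemma}

\begin{proof}
At each complex place the coefficient system has the form $V_\lambda\otimes V_\lambda^\vee$, with the group acting on the second factor through complex conjugation. The representation $\pi_\infty^\vee$ is unitarily induced from the character $(\bar z/z)^{\lambda+\rho}$ of the Borel subgroup $B$. On $B\cap H$, this character times $\delta_B^{1/2}$ equals $\xi\,\delta_{B\cap H}$. So $f\mapsto\int_{K_H}f(k)\,dk$, where $K_H=\mathrm{SO}(n)^{[F^+:\Q]}$, is a nonzero $(H,\xi)$-equivariant form. Such forms are unique up to scalars \cite{AG}, so we may use it in place of $\mathsf P_\infty$.

Evaluation at $1$ identifies the relative Lie algebra complex of the induced representation with the relative complex of $B$ \cite[III.3]{BW}. By Kostant's theorem, the generator in degree $t$ is represented there by
$$
da\wedge d\bar z\otimes(v\otimes v^\vee).
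$$
Here $da$ is a volume form on the positive diagonal matrices modulo $Z^+$, and $d\bar z$ is the wedge product of the conjugates of all the coordinates on $N$. The vector $v$ is a product of highest weight vectors, and $v^\vee$ is the dual product of lowest weight vectors.

To obtain $\gamma_H$, one evaluates this cocycle on a basis of $\mathrm{Lie}(H)/\mathrm{Lie}(K_HZ^+)$, contracts the coefficients, and integrates over $K_H$. The integrand is $K_H$-invariant, so it equals its value at $1$. The basis can be taken in $\mathrm{Lie}(B\cap H)/\mathrm{Lie}(Z^+)$, on which $da\wedge d\bar z$ is a volume form. Since $\langle v,v^\vee\rangle\neq0$, the value at $1$ is nonzero.
\end{proof}

\end{document}
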